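\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\pt{\partial}
\newcommand\eps{\varepsilon}
\newcommand\vt{\vartheta}
\newcommand\ka{\kappa}
\newcommand\la{\lambda}
\newcommand\mc{\mathcal}
\newcommand\fp{\mathfrak p}
\newcommand\tx{\tilde x}
\newcommand\bu{{\mathbf u}}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\Div{div}

\title[Steady Mach reflection]{Steady Mach reflection solutions of the full Euler system with a sonic throat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
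\begin{abstract}
We construct Mach reflection solutions of the 2-D steady full Euler system in which the subsonic region behind the Mach stem is closed by a sonic line. No condition is prescribed downstream. The wall is flat near the reflection and bends away from the flow further on. The solutions exist for every deflection angle $\vt$ slightly above the von Neumann angle $\vt_N$, and they converge to the regular reflection as $\vt\downarrow\vt_N$. We determine the height of the Mach stem by a two-step scheme based on a stream function formulation. The height is asymptotic to an explicit constant divided by $|\log(\vt-\vt_N)|$.
\end{abstract}
\maketitle

\section{Introduction}
In \cite[Chapter IV]{CF}, Courant and Friedrichs describe two ways in which a steady oblique shock meets a wall. In regular reflection, a second shock leaves the wall where the incident shock arrives. In Mach reflection, the two shocks meet at a triple point off the wall. A nearly normal shock, the Mach stem, joins this point to the wall, and a slip line issues from it. The gas that crosses the stem is subsonic. It flows between the wall and the slip line as in a de Laval nozzle, and becomes supersonic again at a throat.

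Von Neumann \cite{vN} proposed a criterion for the onset of Mach reflection: the pressure behind the regular reflection equals the pressure behind a normal shock. The jump conditions contain no length, so they do not give the height of the stem. Finding the flow together with this height is the Mach stem height problem (see \cite{BD}).

This problem was first studied by experiments and approximate models. The measurements in \cite{HR} indicate that the height tends to zero at von Neumann's angle. In \cite{AL,LB,MH}, the height is predicted by treating the subsonic channel as quasi-one-dimensional and imposing a sonic throat.

Rigorous results came later. For regular reflection in self-similar potential flow there is a global theory \cite{ChF}. For Mach reflection, Chen \cite{C1,C2,C3} proved the stability of the configuration near a triple point. The result closest to ours is \cite{C4}. There a steady Mach reflection reaching the wall is obtained by perturbing a flat configuration. A pressure is prescribed downstream, and the height of the stem depends on it. To our knowledge, no Mach reflection whose subsonic region ends at a sonic line has been constructed, nor a family of such flows that tends to the regular reflection at von Neumann's angle.

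In this paper, we construct such a family. The wall is fixed. It is flat up to a distance $L$ behind the reflection point and then bends away from the flow through a finite angle. For every deflection angle $\vt$ slightly above $\vt_N$, we obtain a Mach reflection with a bounded subsonic region and supersonic outflow. The height $h$ of its stem satisfies
\begin{equation}\label{intro}
h\sim\frac{\ka_0L}{\sqrt{1-M_3^2}\,|\log(\vt-\vt_N)|},\qquad
\tan\ka_0=\frac{M_3^2\sqrt{M_2^2-1}}{M_2^2\sqrt{1-M_3^2}},\quad 0<\ka_0<\frac\pi2 .
\end{equation}
Here $M_2$ and $M_3$ are the Mach numbers behind the reflected shock and the normal shock at $\vt_N$. In the experiments cited above, the expansion that produces the throat comes from the trailing edge of a wedge, and here it comes from the wall. We do not treat the trailing edge or angles far from $\vt_N$, and we do not prove uniqueness.

Our scheme loosely parallels the one that Park \cite{P} introduced for transonic shocks in divergent nozzles. He uses a stream function to carry the entropy from the shock and splits the shock location into one number and a shape. In a Pseudo Free Boundary Problem he drops one condition and adjusts one scalar to meet a solvability condition. The dropped condition is restored in a second step. In our Pseudo Free Boundary Problem, named after his, $h$ is given and the adjusted scalar is $\vt$. In the second step we choose $h$ so that $\vt$ takes its prescribed value.

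The monotonicity of the entropy used in \cite{P} is not available here, since at $\vt_N$ the flat configuration exists for every $h$. It is replaced by the sign of an exponentially small signal that travels upstream from the bend (Section \ref{secheight}). Upstream influence through a subsonic layer goes back to the linear theory of Tsien and Finston \cite{TF}.

There are two technical points. First, waves from the slip line return to it from the reflected shock, so the boundary condition is nonlocal up to the triple point. We show that in a conformal coordinate the subsonic layer reflects these waves by a unitary operator. Second, the equations change type. For this we use Friedrichs' positive systems \cite{F}. As in Kuz'min's work on nozzles \cite{K}, the positivity comes from the acceleration of the flow.

Section \ref{secproblem} contains the problem, its stream function formulation and the results. Section \ref{secpseudo} treats the Pseudo Free Boundary Problem, and Section \ref{secheight} determines the height. Two computations are given in Section \ref{secapp}.

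\section{Problem and Theorem}\label{secproblem}
\subsection{Preliminary}
We consider the 2-D steady full Euler system with $\gamma>1$:
\begin{equation}\label{euler}
\Div(\rho\bu)=0,\quad \Div(\rho\bu\otimes\bu+p\mathbb I)=0,\quad
\Div\Big(\rho\bu\Big(\frac{|\bu|^2}2+\frac{\gamma p}{(\gamma-1)\rho}\Big)\Big)=0 .
\end{equation}
Write $\bu=q(\cos\theta,\sin\theta)$, $S=p/\rho^\gamma$ and $M=q/\sqrt{\gamma p/\rho}$. The Bernoulli invariant has one constant value in all flows below, so $\rho$, $q$ and $M$ are functions of $(p,S)$. Set
\[
m=\frac1{\rho q}=-\pt_pq,\qquad k=\pt_pm=\frac{1-M^2}{\rho^2q^3}.
\]
For $M>1$, set $\mu=\arcsin(1/M)$ and $\Lambda(p,S)=\sin\mu\cos\mu/(\gamma p)$.

\begin{definition}
A Mach reflection solution is a weak solution of \eqref{euler} that is Lipschitz up to the boundary in each of four regions. The regions are separated by four $C^{1,1}$ curves issuing from a point $T$: the incident shock, the reflected shock, a shock ending on the wall (the stem), and a streamline across which $p$ and $\theta$ are continuous (the slip line). The pressure increases across each shock in the direction of the flow.
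\end{definition}

\subsection{Flat Mach configuration}
State $0$ is a constant supersonic state with velocity $(q_0,0)$. The incident shock lies on the line $x=-y\cot\beta(\vt)$. It turns state $0$ into a supersonic state $1$ with flow angle $-\vt$.

Let $\fp_1(\theta;\vt)$ be the pressure on the weak branch of the shock polar of state $1$ at flow angle $\theta>-\vt$. State $2$ is the state on this branch with $\theta=0$. State $3$ is the state behind a normal shock in state $0$. We assume:
\begin{itemize}
\item[(N)] There is $\vt_N$ with $\fp_1(0;\vt_N)=p_3$, $\ \pt_\vt\fp_1(0;\vt_N)>0$ and $M_2>1$.
\end{itemize}
Thus von Neumann's criterion is met transversally and the reflected flow is supersonic. In Section \ref{secapp} we verify (N) for $\gamma=7/5$ and all large $M_0$.

Hereafter, the index $2$ refers to $\vt=\vt_N$. At this angle, the four constant states form a Mach reflection over a flat wall for every stem height.

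Let $b=\sqrt{1-M_3^2}$. Choose units so that $\rho_0q_0=1$ and $q_3=b$. Then $\Lambda_2:=\Lambda(p_3,S_2)=\tan\ka_0$.

The supersonic part of a shock polar lies on its weak branch \cite{CF}, so $\pt_\theta\fp_1(0;\vt_N)>0$. The reflected shock makes an angle $\beta_2\in(0,\mu_2)$ with the $x$-axis. Define
\[
R=\frac{1-\Lambda_2\pt_\theta\fp_1}{1+\Lambda_2\pt_\theta\fp_1}\Big|_{(0;\vt_N)},\qquad
\la=\frac{\tan\mu_2-\tan\beta_2}{\tan\mu_2+\tan\beta_2},\qquad
\la_+=\frac{\tan\mu_2}{\tan\mu_2-\tan\beta_2}.
\]
Then $|R|<1$ and $0<\la<1/\la_+<1$. In the regular reflection, a Mach line leaving the wall at $x$ meets the reflected shock at $\la_+x$ and returns to the wall at $x/\la$.

Put
\[
\Pi(p,S)=\int_{p_3}^p\Lambda(p',S)\,dp',\qquad c_\pm=\pm\frac{m\cos(\mu\pm\theta)}{\sin\mu}.
\]
Let $p_*<p_3$ be the sonic pressure for the entropy $S_3$, and let $\theta_*=\Pi(p_*,S_2)$.

\begin{lem}\label{lemwave}
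We have $-\frac14<\theta_*<0$. Along the curve $\theta=\Pi(p,S_2)$, $S=S_2$, $p_*\le p\le p_3$, we have $c_-<0<c_+$ and $dc_+/d|\theta|>0$.
\end{lem}
\begin{proof}
Since $\Lambda\le1/(2\gamma p)$ and $p_3/p_*<(\frac{\gamma+1}2)^{\gamma/(\gamma-1)}$, we get $|\theta_*|<\frac14$. With $'=d/d|\theta|$,
\[
m'=m\cot\mu,\qquad \mu'=-\frac{2+(\gamma-1)M^2}{2(M^2-1)},\qquad c_+'=\frac{m\cos\theta}{\sin^2\mu}(1-\mu')>0 .
\]
The sum $\mu+|\theta|$ decreases while $\mu\ge\frac\pi4$, and it is less than $\frac\pi4+\frac14$ afterwards. Hence $\mu+|\theta|<\frac\pi2$, which gives the signs of $c_\pm$.
\end{proof}

\subsection{Problem}
The wall is a graph $y=y_w(x)$ with slope $\tan\theta_w(x)$. We assume:
\begin{itemize}
\item[(W)] $y_w=0$ for $x\le L$, where $L>0$. The function $\theta_w$ is smooth on $[L,\infty)$,\[
\theta_w=-(x-L)^n\big(a_w+O(x-L)\big)\quad\text{as }x\downarrow L
\]
with $a_w>0$ and an integer $n\ge9$. There is $x_*\in(L,\la_+L)$ with $\theta_w(x_*)=\theta_*$ and $\theta_w'<0$ on $(L,x_*]$.
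\end{itemize}
The condition $x_*<\la_+L$ says that the wall reaches the angle $\theta_*$ before its expansion wave reaches the reflected shock.

Fix $x_*<x_e<x_1<x_2<x_3<\la_+L$ so close to $x_*$ that $\theta_w'<0$, $|\theta_w|<\frac14$ and the conclusions of Lemma \ref{lemwave} hold on $(L,x_3]$. The wall beyond $x_3$ plays no role. We modify it so that $\theta_w$ stays close to $\theta_w(x_3)$ and is eventually constant. Define $p^0(x)$ by $\Pi(p^0,S_2)=\theta_w$, and set $U^0=(p^0,\theta_w)$.

\begin{problem}[Mach reflection problem]\label{pb1}
Given $\vt$, find a Mach reflection solution in $\{x<x_e,\ y>y_w(x)\}$ that equals states $0$ and $1$ on the two sides of the incident shock and satisfies the slip condition on the wall. The triple point $T=(x_T,h)$, $x_T=-h\cot\beta(\vt)$, is unknown.
\end{problem}

\subsection{Stream function formulation}
Let $d\psi=\rho q(\cos\theta\,dy-\sin\theta\,dx)$, with $\psi=0$ on the wall. As in \cite{C1}, we use $(x,\psi)$ as coordinates. The slip line becomes $\psi=h$. For a Lipschitz flow with $\cos\theta>0$, \eqref{euler} is equivalent to $S=S(\psi)$ and
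\[
(q\sin\theta)_x+p_\psi=0,\qquad (m/\cos\theta)_x-(\tan\theta)_\psi=0 .
\]
We recover $y$ from $dy=\tan\theta\,dx+(m/\cos\theta)\,d\psi$. For $U=(p,\theta)$, the system reads
\begin{equation}\label{sys}
U_\psi+A(U,S)U_x=0,\qquad
A=\begin{pmatrix}-m\sin\theta&q\cos\theta\\-k\cos\theta&-m\sin\theta\end{pmatrix}.
\end{equation}
The Rankine--Hugoniot conditions say that the downstream state lies on the polar and that $dx/d\psi=[q\sin\theta]/[p]$ along the shock.

We first describe the layer $0<\psi<h$. States on the polar of state $0$ near state $3$ are parametrized by their flow angle $\sigma$. The pressure $\fp_0(\sigma)$ and entropy $\mathfrak s_0(\sigma)$ are even in $\sigma$, and the slope $dx/d\psi=\mathfrak f(\sigma)$ is odd. If $\sigma(Y)$ is the flow angle behind the stem at $\psi=hY$, then the stem is
\begin{equation}\label{stem}
x=x_s(Y):=x_T-h\int_Y^1\mathfrak f(\sigma(Y'))\,dY' .
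\end{equation}
Set
\[
\eps=bh,\qquad X=\frac{x-x_s(Y)}\eps,\qquad \xi=x_s(0)+\eps X,\qquad
\mc A(U,\sigma)=\frac{A(U,\mathfrak s_0(\sigma))-\mathfrak f(\sigma)\mathbb I}{b}.
\]
The layer is then governed by
\begin{equation}\tag{A}
\begin{gathered}
U_Y+\mc A(U,\sigma(Y))U_X=0\quad(X>0,\ 0<Y<1),\\
\sigma=\theta(0,\cdot),\qquad p(0,\cdot)=\fp_0(\sigma),\qquad \theta(X,0)=\theta_w(\xi).
\end{gathered}
\end{equation}
With $U_3=(p_3,0)$, our units give $\mc A_0:=\mc A(U_3,0)=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. This is the Cauchy--Riemann system for $p+i\theta$.

Behind the reflected shock we use $r_\pm=\theta\pm\Pi(p,S)$ and $\tx=x-x_T$. We label a streamline by the value $s$ of $\tx$ at which it crosses the shock.

For $\vt$ near $\vt_N$, states on the polar of state $1$ near state $2$ are parametrized by the value $\phi$ of $r_+$. This defines smooth functions $S=\mathfrak s_1(\phi)$, $r_-=G(\phi)$ and $d\psi/ds=j(\phi)>0$, which also depend on $\vt$. Since $\Pi_S=0$ at $p=p_3$, we have $G'(0)=R$ at $\vt_N$. With $C_\pm=jc_\pm$, \eqref{sys} and the jump conditions become
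\begin{equation}\tag{B}
\begin{gathered}
\pt_sr_\pm+C_\pm\pt_{\tx}r_\pm=\pm\Pi_S\,\pt_sS\quad(0<s<\tx),\\
\phi(s)=r_+|_{\tx=s},\qquad S=\mathfrak s_1(\phi(s)),\qquad r_-|_{\tx=s}=G(\phi(s)).
\end{gathered}
\end{equation}
At state $2$, $C_\pm=\pm\tan\beta_2/\tan\mu_2$. On the slip line, $s=0$, $Y=1$ and $\tx=\eps X$.

By Lemma \ref{lemwave}, for $\vt=\vt_N$ and $\tx\le x_3$, (B) has a solution with $r_-=0$ and $r_+|_{s=0}=2\theta_w(\tx)$. Its $+$ characteristics are straight and do not converge. We call it the background wave. It equals state $2$ near the shock because $x_3<\la_+L$. It is the regular reflection at $\vt_N$.

\subsection{Restatement of Problem \ref{pb1} and main result}
\begin{problem}\label{pb2}
Given $\vt$, find $h>0$, a solution of \textup{(A)} for $\xi<x_1$, and a solution of \textup{(B)} for $\tx<x_3$, such that $(p,\theta)$ agree on the slip line for $\xi<x_1$.
\end{problem}

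Hereafter, constants depend only on $\gamma$, $M_0$, $\vt_N$ and the wall unless otherwise specified.

\begin{thm}\label{mainthm}
Assume \textup{(N)} and \textup{(W)}. There are $\delta_0,C_*,C,c>0$ such that Problem \ref{pb2} has a Lipschitz solution for every $\vt\in(\vt_N,\vt_N+\delta_0)$. It satisfies
\begin{equation}\label{mainest}
|U-U^0(\xi)|+|\eps^{-1}U_X-(U^0)'(\xi)|\le Ch,\qquad |\sigma|\le e^{-c/h},\qquad \sigma(1)<0,
\end{equation}
and $r_\pm$ differ from the background wave by at most $Ch$. As $\vt\downarrow\vt_N$, we have $h\to0$ and
\begin{equation}\label{law}
\vt-\vt_N=(C_*+o(1))\,h^n\exp\Big(-\frac{\ka_0L}{bh}\Big).
\end{equation}
\end{thm}

\begin{thm}\label{eulerthm}
Assume \textup{(N)} and \textup{(W)}. For every $\vt>\vt_N$ close enough to $\vt_N$, Problem \ref{pb1} has a solution with the following properties.
\begin{itemize}
\item[(i)] The flow is subsonic exactly in a bounded region enclosed by the stem, the wall, the slip line and a sonic curve. This curve lies within $O(h)$ of $x=x_*$. The flow is supersonic on all of $x=x_e$.
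\item[(ii)] The height $h$ satisfies \eqref{law}, and hence \eqref{intro}.
\item[(iii)] As $\vt\downarrow\vt_N$, the solution converges in $L^1_{\rm loc}$ to the regular reflection at $\vt_N$.
\end{itemize}
\end{thm}
\begin{proof}
Take the solution in Theorem \ref{mainthm}, and complete it by states $0$ and $1$ ahead of the shocks. The form $dy$ is closed across all interfaces, and $y_\psi>0$. Thus $(x,\psi)\mapsto(x,y)$ is bi-Lipschitz, and we obtain a solution of Problem \ref{pb1}. The shocks are close to those at $\vt_N$, so they are compressive.

By \eqref{mainest}, $x=\xi+o(h)$ and $p=p^0(x)+O(h)$ in the layer, and $p_x\le-c$ near $x_*$. Since $p^0-p_*$ changes sign only at $x_*$, each streamline of the layer has exactly one sonic point. This gives (i). The other two statements follow directly from Theorem \ref{mainthm}.
\end{proof}

\begin{remark}
For $\vt$ near $\vt_N$, the regular reflection also exists in $\{x<x_e\}$, by the construction of the background wave. So for $\vt>\vt_N$ the same wall and inflow admit both patterns.
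\end{remark}

We prove Theorem \ref{mainthm} in two steps.
\begin{itemize}
\item[1.] For each small $h$, we find a flow and an angle $\vt$ that satisfy the conditions of Problem \ref{pb2} (Section \ref{secpseudo}).
\item[2.] We prove \eqref{law} for every such solution, and use it to choose $h$ when $\vt$ is prescribed (Section \ref{secheight}).
\end{itemize}

\section{Pseudo Free Boundary Problem}\label{secpseudo}
\begin{problem}[Pseudo Free Boundary Problem]\label{pb3}
Given $h>0$, find $\vt$ and a flow that satisfy all the conditions in Problem \ref{pb2}.
\end{problem}

To state our result we need an approximate solution and some function spaces.

Substitute $\bar U=(\bar p,\bar\theta)=\sum_{j=0}^5\eps^jU^j(\xi,Y)$ into the equation in (A) with $\sigma=0$. At order $\eps^j$, this gives $U^j_Y$ in terms of $U^0,\dots,U^{j-1}$. We fix the two constants of integration by requiring $\bar\theta=\theta_w$ at $Y=0$ and $\bar\theta=\Pi(\bar p,S_2)$ at $Y=1$, to that order. This is possible since $\Lambda>0$.

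Each $U^j$ is a polynomial in $Y$ and contains at most $j$ derivatives of $\theta_w\in W^{9,\infty}$. So $\bar U=U_3$ for $\xi\le L$. The residuals in the equation and at $Y=1$ are $O(\eps^6)$, together with their derivatives in $(\xi,Y)$ up to order $3$. We look for
\[
U=\bar U+W,\qquad W=(P,\Theta).
\]

Let $\Sigma=(0,\infty)\times(0,1)$ and $z=X+iY$, so that $T$ is the point $z=i$. The function
\[
\omega=\tau+i\upsilon=\frac2\pi\log\Big(2\cosh\frac{\pi z}2\Big)
\]
maps $\Sigma$ conformally onto $\mathbb S=\{0<\upsilon<1\}$. The slip line goes to the upper side, where $d\tau=\coth(\pi X/2)\,dX$. The stem and the wall together go to the lower side. For large $X$, $\omega=z+O(e^{-\pi X})$.

Let $\varrho$ be smooth and positive on $\overline\Sigma\setminus\{i\}$, equal to $|z-i|$ near $i$ and to $1$ for $|z-i|\ge\frac12$. Put $Z=(\varrho\pt_X,(1-Y)\pt_Y)$. For a positive weight $w(X)$, define
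\begin{align*}
\|f\|_{\mc Y^l_w}&=\sum_{|\alpha|\le l}\|w\varrho^{-1}Z^\alpha f\|_{L^2(\Sigma)},&
\|W\|_{\mc X^l_w}&=\|wW\|_{L^2(\Sigma)}+\|\nabla W\|_{\mc Y_w^l},\\
\|g\|_{\mc G^s_w}&=\|wg\|_{L^2(dX)}+\|wg_X\|_{H^s(d\tau)},&
\|g_s\|_{\mc Q^s_w}&=w(0)\big(|g_s(0)|+\|\pt_Yg_s\|_{H^s}\big).
\end{align*}
Here $g$ is a function on the slip line. The function $g_s$ is even or odd on $(-1,1)$, and its $H^s$ norm is taken in the variable $\operatorname{artanh}Y$.

Elements of $\mc X_w^l$ satisfy $\Theta=0$ on $Y=0$. To remove the corner at the foot of the stem, extend $P,f_2$ evenly and $\Theta,f_1$ oddly in $Y$, where $f=(f_1,f_2)$. We require these extensions of $W$ and $f$ to be in $H^{l+1}$ and $H^l$ on $(0,1)\times(-\frac14,\frac14)$. All our equations respect this parity. The spaces of solutions and of data are
\[
\mc X_w=\{W\in\mc X^2_w:\ W|_{Y=1}\in\mc G^2_w,\ W|_{X=0}\in\mc Q_w^2\},\qquad
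\mc D_w=\mc Y^3_w\times\mc Q^2_w\times\mc G^2_w,
\]
where the second component of a datum is even.

The outgoing and incoming waves on the slip line are measured by
\[
v_\pm[W]=(\Theta_X\pm\Lambda_2P_X)|_{Y=1},\qquad
\tn{v}_{w,a}^2=\sum_{j=0}^2\nu^{2j}\int_{X<a}w^2|\pt_\tau^jv|^2\,d\tau .
\]
We omit $a$ when $a=\infty$. Finally, let $w_\eps=1+e^{-\ka(X-L/\eps)}$ and
\[
\mc K_h=\big\{W:\ \|W\|_{\mc X_{w_\eps}}\le M_*\eps^4,\quad \tn{v_+[W]}_{w_\eps,L/\eps}\le\eps^4\big\}.
\]
This is a compact convex subset of $\mc H=L^2(\Sigma,e^{-X}dXdY)$.

We choose, in this order, small $\nu$, small $\ka\le\ka_0/2$, a small cutoff length $\eta$, a large $M_*$, and then small $h$. All $o(1)$ terms refer to $h\to0$ and are uniform on $\mc K_h$. A quantity is exponentially small if it is $O(e^{-c/\eps})$.

\begin{prop}\label{proppseudo}
There are $h_0>0$ and maps $\mc J_h:\mc K_h\to\mc K_h$, $0<h\le h_0$, such that $(h,W)\mapsto\mc J_hW$ is continuous in the topology of $\mc H$. Every fixed point of $\mc J_h$ gives a solution of Problem \ref{pb3}. In particular, by the Schauder theorem, Problem \ref{pb3} has a solution.
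\end{prop}

\subsection{Linearization}
Fix $W^*=(P^*,\Theta^*)\in\mc K_h$. Put $\sigma^*=\Theta^*(0,\cdot)$ and $(p_T,\theta_T)=U_3+W^*(i)$. By (N), the equation
\begin{equation}\label{triple}
\fp_1(\theta_T;\vt)=p_T
\end{equation}
defines $\vt=\vt[W^*]$. Let $S_T$ be the entropy of the corresponding state behind the reflected shock. The quantities $\sigma^*$, $\vt-\vt_N$ and $S_T-S_2$ are exponentially small. We define $\xi$ by \eqref{stem} with these $\vt$ and $\sigma^*$. Note that $\xi<\eps X$.

Let $\chi_e(\xi)$ be a cutoff equal to $1$ for $\xi\le x_1$ and to $0$ for $\xi\ge x_2$. Put
\begin{gather*}
\mc A^*=\mc A(\bar U+\chi_eW^*,\chi_e\sigma^*),\qquad BW=\big(\pt_U\mc A(\bar U,0)[W]\big)\bar U_\xi,\\
\bar\Lambda=\Lambda(\bar p|_{Y=1},S_2),\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{gather*}
Our linear operator acts on $W$ and on a constant $d$:
\begin{equation}\label{Ldef}
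\mc L(W,d)=\Big(W_Y+\mc A^*W_X+\eps BW+\eps\mathfrak d(\xi)JW,\ \ P|_{X=0},\ \ (\Theta-\bar\Lambda P)|_{Y=1}-d\chi_e\Big).
\end{equation}
The damping $\mathfrak d\ge0$ vanishes for $\xi\le x_1$, so it does not affect Problem \ref{pb3}. The constant $d$ will be the value of $r_-$ at $T$. It is fixed by the solvability condition of the linear problem, and this is how $\vt$ is adjusted.

On a unit square, $\sup|u|$ is bounded by the $L^2$ norms of $u,u_X,u_Y,u_{XY}$. Apply this on unit blocks and on rescaled dyadic annuli about $i$. We get
\[
\sup w|W|+\sum_{1\le|\alpha|\le l-1}\sup w\varrho^{-1}|Z^\alpha W|\le C\|W\|_{\mc X_w^l},
\]
and the suprema over unit blocks are square summable.

In particular, $a=\mc A^*-\mc A(\bar U,0)$ and $Za$ are $O(M_*\eps^4)$ in $L^\infty$. For $|\alpha|=2,3$, $\varrho^{-1}Z^\alpha a$ is $O(M_*\eps^4)$ in $L^2$ on each block. The Leibniz rule gives, for $l=2,3$ and $j\le3$,
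\begin{equation}\label{product}
\|aW_X\|_{\mc Y^l_w}\le\eps^3\|W\|_{\mc X_w^l},\qquad
\|aW\|_{\mc Y^3_w}+\|w[\pt_X^j,a]W_X\|_{L^2}\le\eps^3\|W\|_{\mc X^2_w}.
\end{equation}
The second estimate is taken over $X>1$. In it, $a_{XX}W_{XX}$ is estimated using $H^1\subset L^4$.

\subsection{Linear boundary value problem behind the stem}\label{submodel}
We call a weight $w$ admissible if $-\bar\ka\le w'/w\le0$ for some $\bar\ka<\ka_0$, all derivatives of $\log w$ are bounded, and $\int_0^\infty w^2\le Cw(0)^2$. Constants in this subsection depend on $w$ only through these bounds.

On $\mathbb S$ we regard $w$ as the function of $\tau$ given by its values on the upper side. This is comparable to $w(X)$. Consider
\begin{equation}\label{strip}
V_{\bar\omega}=\varphi\ \text{ in }\mathbb S,\qquad \im V|_{\upsilon=0}=g_0,\qquad \im(e^{-i\ka_0}V)|_{\upsilon=1}=g_1 .
\end{equation}

\begin{lem}\label{lemstrip}
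Let $w$ be admissible, $w\varphi\in L^2$ and $wg_0,wg_1\in H^{1/2}$.
\begin{itemize}
\item[(i)] Problem \eqref{strip} has a unique solution with $wV\in H^1(\mathbb S)$, and this norm is bounded by the norms of the data.
\item[(ii)] Suppose that the data vanish for $\tau<0$, and let $\ka_0<\ka_2<\pi$. Then $V=ae^{\ka_0\omega}+V'$, where
\[
a=\int e^{-\ka_0\tau}(g_0-g_1)\,d\tau-2\re\iint e^{-\ka_0\omega}\varphi ,
\]
and $\|e^{-\ka_2\tau}V'\|_{H^1}$ is bounded by the norms of the data with weight $e^{-\ka_2\tau}$.
\item[(iii)] For $\varphi=g_0=0$, let $\mc Sg_1=\im(e^{i\ka_0}V)|_{\upsilon=1}$. Then $\mc S$ commutes with $\pt_\tau$ and is bounded on $L^2(w^2d\tau)$. If $\bar\ka\le\ka_0/2$, its norm is at most $1+C\bar\ka$, with $C$ depending only on $\ka_0$.
\end{itemize}
\end{lem}
\begin{proof}
1. The function $\tilde V=e^{-\ka_0\omega}V$ has prescribed imaginary part on both sides. After a Fourier transform in $\tau$, this is a two-point problem for an ordinary differential system. It is uniquely solvable, with the usual elliptic estimate, except at the exponents of the homogeneous solutions $\tilde V=e^{j\pi\omega}$, $j\in\mathbb Z$.

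So \eqref{strip} is uniquely solvable with weight $e^{-\ka'\tau}$ whenever $\ka'\notin\ka_0+\pi\mathbb Z$. The solution does not change while $\ka'$ stays between two consecutive exceptional values. Data in a unit block therefore give a solution that decays in both directions at any rate less than $\ka_0$. Summing over blocks gives existence and the estimate in (i).

A homogeneous solution $\tilde V$ extends by reflection to a Laurent series in $e^{\pi\omega}$. The condition $wV\in H^1$ makes all its coefficients vanish. This gives uniqueness.

2. In (ii), let $V'$ be the solution with weight $e^{-\ka_2\tau}$. The same expansion gives $V-V'=ae^{\ka_0\omega}$ with $a$ real. The function $\int_0^1\re\tilde V\,d\upsilon$ tends to $a$ at $-\infty$ and to $0$ at $+\infty$. Its derivative is $e^{-\ka_0\tau}(g_1-g_0)+2\re\int_0^1e^{-\ka_0\omega}\varphi\,d\upsilon$. This gives the formula for $a$.

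3. In (iii), write $V=\int e^{i\zeta\omega}\hat v(\zeta)\,d\zeta$ with $V$ real on $\upsilon=0$. Then $\mc S$ is the Fourier multiplier $\sinh(\zeta-i\ka_0)/\sinh(\zeta+i\ka_0)$. Hence it is unitary on $L^2(d\tau)$.

By the Schwarz formula for the strip, its kernel away from the origin is $\sin(2\ka_0)\,e^{\ka_0\tau}/(e^{\pi\tau}-1)$. So the kernel of $w\mc Sw^{-1}-\mc S$ is bounded by $C\bar\ka(1+|\tau-\tau'|)e^{-(\ka_0-\bar\ka)|\tau-\tau'|}$. Young's inequality finishes the proof.
\end{proof}

Define the model operator
\[
\mc L_0(W,d)=\big(W_Y+\mc A_0W_X,\ P|_{X=0},\ (\Theta-\Lambda_2P)|_{Y=1}-d\big),
\]
and give $d$ the norm $w(0)|d|$.

\begin{lem}\label{lemmodel}
Let $w$ be admissible. For $l=2,3$,
\[
\mc L_0:\ \mc X^l_w\times\R\to\mc Y^l_w\times\mc Q^{l-1/2}_w\times\mc G_w^{l-1/2}
\]
is an isomorphism. For data $(0,0,g)$, the solution satisfies $v_+[W]=\mc Sg_X$.

If $\|\mc L_1-\mc L_0\|\le\delta$ for both values of $l$ and $\delta$ is small, then $\mc L_1^{-1}$ is bounded from $\mc D_w$ to $\mc X_w\times\R$. Between these spaces, $\|\mc L_1^{-1}-\mc L_0^{-1}\|\le C\delta$.
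\end{lem}
\begin{proof}
1. Let the data be $(f,g_s,g)$, and identify $W=P+i\Theta$ and $f=f_1+if_2$. The equation is $W_Y-iW_X=f$. So $V=W_X$ must satisfy
\begin{gather*}
2V_{\bar z}=if_X,\qquad \im V=f_1-g_s'\ \text{ on the stem},\qquad \im V=0\ \text{ on the wall},\\
\im(e^{-i\ka_0}V)=g_X\cos\ka_0\ \text{ on the slip line}.
\end{gather*}
In the variable $\omega$, this is \eqref{strip}.

The $L^2$ norms of first derivatives are conformally invariant. Away from the foot $z=0$, $d\tau d\upsilon$ is comparable to $\varrho^{-2}dXdY$. By parity, the lower datum near the foot is the trace of an $H^1$ function. Hence Lemma \ref{lemstrip} gives a unique $V$ with $\|V\|_{\mc Y^0_w}$ bounded by the data. Near the foot we use the Poincar\'e inequality for this bound.

2. The form $V\,dX+(iV+f)\,dY$ is closed. Let $W$ be its primitive with $W(0)=g_s(0)$. Then $W$ satisfies the conditions on the wall and the stem. It satisfies the condition on the slip line for exactly one $d$, and evaluation at $i$ bounds $w(0)|d|$.

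Integrating in $Y$ from the wall bounds $\|w\Theta\|_{L^2}$. The condition on the slip line and $\int w^2\le Cw(0)^2$ then bound $\|wP\|_{L^2}$.

3. On unit blocks and rescaled dyadic annuli, apply the local elliptic estimates to $W$ minus a constant, after reflecting at the foot. They bound $\nabla W$ in $H^l$ away from $Y=1$. Up to $Y=1$, they bound $\pt_X^j\nabla W$ in $L^2$ for $j\le l$. The equation expresses $(1-Y)\pt_Y$ derivatives through $X$ derivatives. Summing over the blocks and annuli gives the bound in $\mc X_w^l$.

4. By a Neumann series, $\mc L_1$ is invertible for $l=2,3$, and the two inverses agree. Data $(f,0,0)\in\mc D_w$ are covered by $l=3$.

Data $(0,g_s,g)$ give a solution in $\mc X^2_w$ by the case $l=2$. The map from $(g_s,g)$ to the two traces of this solution is bounded on $\mc Q_w^s\times\mc G^s_w$ for $s=\frac32$ and $s=\frac52$. By interpolation it is bounded for $s=2$. The same argument applies to $\mc L_1^{-1}-\mc L_0^{-1}$.
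\end{proof}

\subsection{Linear boundary value problem of mixed type}
For $\xi\ge L+\eta$, we use an operator $\mc L_2$ on $\R\times(0,1)$. It consists of the first and third components of \eqref{Ldef} with $d=0$, modified in $\xi<L+\eta$ as follows. We cut $W^*$ and $\sigma^*$ off so that they vanish for $\xi<L$, and we let $\mathfrak d$ be a large constant for $\xi\le L+\eta/2$. We also take $\mathfrak d$ to be a large constant for $\xi\ge x_2$.

\begin{lem}\label{lemmixed}
The problem $\mc L_2W=(f,g)$, $\Theta|_{Y=0}=0$, has a unique solution with
\[
\|W\|_{\mc X^2}+\|W|_{Y=1}\|_{H^3}\le C_\eta\,\eps^{-1}\big(\|f\|_{\mc Y^3}+\|g\|_{H^3}\big).
\]
The norms are taken on $\R\times(0,1)$ with $w=\varrho=1$.
\end{lem}
\begin{proof}
1. Let $W^j=\pt_X^jW$, $j\le3$. By \eqref{product},
\[
W^j_Y+\mc A^*W^j_X+\eps\big(B^0+j\mc A^0_\xi+\mathfrak dJ\big)W^j=\pt_X^jf+E_j,\qquad \|E_j\|_{L^2}\le C_\eta\eps^2\|W\|_{\mc X^2}.
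\]
Here $\mc A^0=\mc A(U^0,0)$, and $B^0$ is $B$ with $U^0$ in place of $\bar U$.

The matrix $J\mc A^*$ is symmetric. Multiply by $e^{\Phi}JW^j$, where $\Phi=-\int^\xi K_j-\eps Yk_j(\xi)$ and $K_j,k_j$ are compactly supported. Up to divergences and $O(\eps^2)|W^j|^2$, the left side becomes $\eps e^\Phi(Q_j(W^j)+\mathfrak d|W^j|^2)$, where
\begin{equation}\label{Qj}
Q_j(W)=W\cdot J\Big(B^0+\big(j-\tfrac12\big)\mc A^0_\xi+\tfrac12K_j\mc A^0\Big)W+k_jP\Theta .
\end{equation}
In Section \ref{secapp} we choose $K_j$ and $k_j$ so that $Q_j$ is positive definite on $[L+\eta/2,x_3]$. We take $\mathfrak d$ so large that $Q_j+\mathfrak d|\cdot|^2$ is uniformly positive everywhere.

The boundary term is $e^\Phi P^j\Theta^j$. It vanishes at $Y=0$. At $Y=1$, we have $\Theta^j=\bar\Lambda P^j+\pt_X^jg$ plus lower derivatives of $P$ multiplied by $O(\eps)$, and $\bar\Lambda\ge c>0$. Summing over $j$, we obtain
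\[
\eps\sum_{j\le3}\|W^j\|_{L^2}^2+\|W|_{Y=1}\|^2_{H^3}\le C_\eta\big(\eps^{-1}\|f\|_{\mc Y^3}^2+\|g\|_{H^3}^2+\eps^3\|W\|^2_{\mc X^2}\big).
\]
The equation gives $\|W\|_{\mc X^2}\le C_\eta(\sum_j\|W^j\|_{L^2}+\|f\|_{\mc Y^2})$. This proves the estimate and uniqueness.

2. For existence, mollify the coefficients in $X$ and add a term $\mathfrak d'JW$ with a constant $\mathfrak d'\ge0$. The estimate of $\sum_j\|W^j\|_{L^2}$ remains valid, uniformly for $\mathfrak d'$ in bounded sets.

For large $\mathfrak d'$, the problem and its adjoint are symmetric positive with dissipative boundary conditions. Duality gives an $L^2$ solution, and tangential mollifiers and difference quotients give three $X$ derivatives, as in \cite{F}. Since $\mathfrak d'JW$ is a bounded perturbation, the method of continuity lets us decrease $\mathfrak d'$ to $0$. Finally we remove the mollification by weak compactness.
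\end{proof}

Let $\chi_1(\xi)$ equal $1$ for $\xi\le L+2\eta$ and $0$ for $\xi\ge L+3\eta$. Put $\chi_2=1-\chi_1$. In the next lemma, $\|D\|$ is the norm in $\mc D_{w_\eps}$.

The operators $\mc L_0$ and $\mc L_1$ are used with $w_\eps$ modified to decay at rate $\ka$ for $\xi>x_3$. This weight is admissible uniformly in $\eps$, with $\bar\ka=\ka$.

\begin{lem}\label{lemglue}
The operator $\mc L$ has a linear right inverse $D\mapsto(W,d)$ such that
\begin{gather*}
\|W\|_{\mc X_{w_\eps}}\le C_\eta\big(\|D\|+\eps^{-1}\|\chi_2D\|\big),\\
\tn{v_+[W]-v_+[\mc L_0^{-1}\chi_1D]}_{w_\eps,L/\eps}\le C\eta\|D\|+C_\eta\big(\eps\|D\|+\|\chi_2D\|\big).
\end{gather*}
\end{lem}
\begin{proof}
Let $\mc L_1$ be $\mc L_0$ plus the part of $\mc L-\mc L_0$ that acts on $W$, cut off between $\xi=L+4\eta$ and $\xi=L+5\eta$. By \eqref{product}, Lemma \ref{lemmodel} applies with $\delta=C\eta$.

Take cutoffs $\tilde\chi_j$ equal to $1$ on the support of $\chi_j$, with $\tilde\chi_1$ supported in $\xi\le L+4\eta$ and $\tilde\chi_2$ in $\xi\ge L+\eta$. Put
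\[
(W_1,d_1)=\mc L_1^{-1}\chi_1D,\qquad W_2=\mc L_2^{-1}\chi_2D,\qquad \mc ED=(\tilde\chi_1W_1+\tilde\chi_2W_2,\ d_1).
\]
Then $\mc L\mc E=I+\mc E_1+\mc E_2$, where
\[
\mc E_1D=\big(\eps\tilde\chi_1'\mc A^*W_1,\ 0,\ (\tilde\chi_1-\chi_e)d_1\big),\qquad
\mc E_2D=\big(\eps\tilde\chi_2'\mc A^*W_2,\ 0,\ 0\big).
\]
We have $|d_1|\le Ce^{-\ka L/\eps}\|D\|$, and $1\le w_\eps\le2$ for $\xi\ge L$. Hence $\|\mc E_1D\|\le C_\eta\eps\|D\|$ and $\|\mc E_2D\|\le C_\eta\|\chi_2D\|$.

Moreover $\chi_2\mc E_2=0$, so $\mc E_2^2=0$ and $\|(\mc E_1+\mc E_2)^2\|\le C_\eta\eps$. Thus $D'=(I+\mc E_1+\mc E_2)^{-1}D$ exists, and
\[
\|D'-D\|\le C_\eta(\eps\|D\|+\|\chi_2D\|).
\]
Take $(W,d)=\mc ED'$. The first estimate follows from Lemmas \ref{lemmodel} and \ref{lemmixed}. The second follows from Lemma \ref{lemmodel}, since $W$ agrees with $\mc L_1^{-1}\chi_1D'$ for $\xi<L+\eta$.
\end{proof}

\subsection{Supersonic flow behind the reflected shock}
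Let $r(X)$ be the value of $\theta+\Pi(p,S_T)$ at $(p,\theta)=(\bar U+W^*)(X,1)$. Fix $\la'\in(1/\la_+,1)$ with $\la'x_3<L$.

\begin{lem}\label{lemouter}
System \textup{(B)} with $\vt=\vt[W^*]$ and $r_+=r$ on $s=0$ has a Lipschitz solution for $\tx<x_3$. It lies within $C\eps$ of the background wave and depends continuously on $(h,W^*)$. On the slip line,
\[
v_{\rm in}:=\pt_Xr_-=\mc Rr'+N,\qquad \mc Rv:=R\la\,v\circ\tilde\la ,
\]
with the following properties.
\begin{itemize}
\item[(i)] $\tilde\la(X)=\la X$ for $X\ge L/\eps$. As a function of $\log X$, $\log(\tilde\la(X)/(\la X))$ is exponentially small in $L^\infty$, and its derivative is exponentially small in $H^1$.
\item[(ii)] There is $c_0>0$ such that, for $w=w_\eps$ and for $w=e^{-\ka'X}$ with $\ka\le\ka'\le\ka_0$,
\[
\tn{N}_{w,x_3/\eps}\le e^{-c_0/\eps}\tn{r'}_{w,L/\eps}.
\]
\item[(iii)] $\tn{v_{\rm in}}_{1,x_3/\eps}$ is exponentially small.
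\end{itemize}
\end{lem}
\begin{proof}
1. We first write (B) in terms of $u_\pm=\pt_{\tx}r_\pm$. Differentiation gives
\begin{equation}\label{ueq}
\pt_su_\pm+C_\pm\pt_{\tx}u_\pm=-u_\pm\pt_{\tx}C_\pm\pm\frac{\Lambda_S}{2\Lambda}(u_+-u_-)\mathfrak s_1'(\phi)\phi'(s)=:F_\pm .
\end{equation}
The $F_\pm$ are quadratic forms in $(u_+,u_-,\phi'(s))$. Every term of $F_-$ contains $u_-$ or $\phi'$.

Along the shock, (B) gives
\[
(1-\Pi_S\mathfrak s_1')\phi'=(1-C_+)u_+,\qquad (G'+\Pi_S\mathfrak s_1')\phi'=(1-C_-)u_- .
\]
We write these as
\begin{equation}\label{ubc}
\phi'=\alpha_1(\phi)u_+,\qquad u_-=\alpha_2(\phi)u_+\qquad\text{on }\tx=s .
\end{equation}
At state $2$, $\alpha_2=R\la$.

Conversely, suppose that \eqref{ueq} and \eqref{ubc} hold with $\phi(0)=r(0)$ and $u_+=\pt_{\tx}r$ on $s=0$. Here $r_\pm$ are defined by integrating $u_\pm$ in $\tx$ from the values $\phi$ and $G(\phi)$ on the shock. Then the residuals in (B) are independent of $\tx$ and vanish on the shock. So (B) holds.

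2. Use the coordinates $\ell=\log\tx$ and $t=s/\tx\in[0,1]$. Then \eqref{ueq} becomes
\begin{equation}\label{transport}
(1-tC_\pm)\pt_tu_\pm+C_\pm\pt_\ell u_\pm=\tx F_\pm .
\end{equation}
In the background wave, $1-tC_\pm\ge c>0$. Indeed $C_-<0$, and $tC_+=1-x'/\tx$ on the characteristic issuing from $(x',0)$ with $x'\ge L$.

We solve for $u_+$ from $t=0$ and then for $u_-$ from $t=1$. In both cases $\ell$ increases along characteristics, so no condition is needed at $\tx=x_3$. Let $|\cdot|_{x'}$ denote the norm of $H^2(\ell<\log x')$, with a supremum over $t$ where appropriate. From
\[
r_\pm(\ell,t)=r_\pm(\ell+\log t,1)+\tx\int_t^1u_\pm\Big(\ell+\log\frac t{t'},t'\Big)\frac{t\,dt'}{t'^2},
\]
the norms of $\phi-\phi(0)$ and $r_\pm-r_\pm(T)$ are bounded by $C|u|_{x'}$. This stays true with any nonincreasing weight in $\tx$.

Now iterate, freezing the coefficients and $F_\pm$ at the previous iterate. Estimate the difference from the background wave in $H^2$ with weight $e^{-K\tx}$. Since $|C_\pm|\ge c$, the weight adds a damping $cK\tx$ to the energy estimate of \eqref{transport}. A source $\tx F$ therefore contributes at most $CK^{-1/2}$ times the norm of $F$.

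All terms that are linear in the previous difference have this form, because the background $u_+$ vanishes for $\tx\le L$ and on the shock. Fix $K$ large. For small data, the iteration preserves a ball of radius proportional to the data and contracts in the corresponding $L^2$ norm.

Our data differ from those of the background wave by $O(\eps)$ in $|\cdot|_{x_3}$. Indeed, for $X>L/(2\eps)$, passing from $X$ to $\ell$ derivatives costs at most $\eps^{-3}$ on $W^*=O(\eps^4)$. For $X<3L/(4\eps)$, $W^*$ is exponentially small. This proves existence and continuous dependence.

3. Let $x'\le x_3$. Cut the datum $u_+|_{s=0}$ off smoothly between $\tx=\la''x'$ and $\tx=\la'x'$, where $1/\la_+<\la''<\la'$. The new datum is exponentially small, since $\la'x_3<L$. As \eqref{ueq} and \eqref{ubc} are homogeneous in $u$, the norm of the new solution is at most $C$ times that of its datum.

The two solutions coincide upstream of the $+$ characteristic that ends on the shock at $\tx=x'$. Indeed, backward characteristics and streamlines stay in that region, so Gronwall's inequality applies to the difference. Also, the equation for $u_-$ is linear and homogeneous in $(u_-,\phi')$. Hence
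\begin{equation}\label{causal}
|u_-|_{x'}\le C|\phi'|_{x'}\le C\big|u_+|_{s=0}\big|_{\la'x'} .
\end{equation}
This gives (iii).

4. For $\tx\le3L/4$, the solution is exponentially close to state $2$. From a point of the slip line, follow the $-$ characteristic back to the shock, and then the $+$ characteristic back to the slip line. This defines $\tilde\la$ for $\tx\le L/2$. We interpolate it to $\la X$ on $L/2\le\tx\le3L/4$. Then (i) holds.

Integrating \eqref{transport} along the two characteristics, and using $\alpha_2=R\la$ at state $2$, we obtain
\[
\tn{N}_{1,a}\le e^{-c/\eps}\tn{r'}_{1,a}\qquad\text{for }1\le a\le L/(2\eps).
\]
For $L/(2\eps)\le a\le x_3/\eps$, \eqref{causal} gives $\tn N_{1,a}\le\eps^{-C}\tn{r'}_{1,\la'a}$. In this range, $w(a)/w(\la'a)\le e^{-c/\eps}$ for all the weights in (ii). Multiply by $w(a)$ and sum over unit intervals. This proves (ii).
\end{proof}

In the variable $\tau$, the map $X\mapsto\la X$ has derivative $\la\coth(\pi\la X/2)/\coth(\pi X/2)\in[\la,1]$ and bounded second derivative. By (i), $\mc R$ therefore has norm at most $|R|\sqrt\la\,(1+C\nu+o(1))$ for our nonincreasing weights. Since $|R|<1$, we can fix $\nu$, and then $\ka$ by Lemma \ref{lemstrip}(iii), so that
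\begin{equation}\label{loop}
\tn{\mc Rv}_{w,a}\le\la^{1/2}\tn{v}_{w,\la'a},\qquad \tn{\mc Sv}_w\le\la^{-1/4}\tn v_w
\end{equation}
for $1\le a\le\infty$ and all admissible $w$ with $\bar\ka\le\ka$.

\subsection{Proof of Proposition \ref{proppseudo}}
1. Given $W^*\in\mc K_h$, define $D=(f,g_s,g)$ by
\begin{align*}
f&=-\chi_e\big(\bar U_Y+\mc A(\bar U+W^*,\sigma^*)\bar U_X-\eps BW^*\big),\qquad g_s=\fp_0(\sigma^*)-p_3,\\
g&=\chi_e\int_0^Xv_{\rm in}+\chi_e\big(\Pi(\bar p+P^*,S_T)-\bar\Lambda P^*-\bar\theta\big).
\end{align*}
Let $(W,d)$ be given by Lemma \ref{lemglue}, and put $\mc J_hW^*=W$.

Let $D_{\rm in}=(0,0,\chi_e\int_0^Xv_{\rm in})$. The difference $D-D_{\rm in}$ consists of three kinds of terms:
\begin{itemize}
\item the residuals of $\bar U$, which have norm $O(\eps^{11/2})$;
\item terms quadratic in $W^*$, which have norm $O(M_*^2\eps^8)$;
\item exponentially small terms from $\sigma^*$ and $S_T-S_2$, supported in $\xi\ge L$.
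\end{itemize}
So $\|D-D_{\rm in}\|\le C\eps^{11/2}$.

For $X<L/\eps$, $r'-v_+[W^*]$ is quadratic in $W^*$. By Lemma \ref{lemouter} and \eqref{loop},
\[
\tn{v_{\rm in}}_{w_\eps,x_3/\eps}\le(\la^{1/2}+o(1))\eps^4 .
\]
The part of $D_{\rm in}$ in $X\ge L/\eps$ is exponentially small by Lemma \ref{lemouter}(iii). Hardy's inequality on $X<L/\eps$ then gives $\|D_{\rm in}\|\le C\eps^4$, with $C$ independent of $\eta$ and $M_*$.

Lemmas \ref{lemmodel} and \ref{lemglue} and \eqref{loop} now give
\[
\|W\|_{\mc X_{w_\eps}}\le C_\eta\eps^4,\qquad
\tn{v_+[W]}_{w_\eps,L/\eps}\le\big(\la^{1/4}+C\eta+o(1)\big)\eps^4 .
\]
Choose $\eta$ with $\la^{1/4}+C\eta<1$, then $M_*=C_\eta$, and then $h_0$. Thus $\mc J_h$ maps $\mc K_h$ into itself.

2. Suppose that $(h_j,W^*_j)$ converges, with $h_j\to h>0$. By the uniform bounds, the coefficients converge locally uniformly and the data converge weakly. The problems for $\mc L_1$ and $\mc L_2$ have unique solutions, so their solutions converge weakly. The series for $(I+\mc E_1+\mc E_2)^{-1}$ converges uniformly. Hence $\mc J_{h_j}W^*_j$ converges weakly to the image of the limit, and so it converges in $\mc H$.

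3. At a fixed point, $U=\bar U+W$ satisfies (A) for $\xi<x_1$. It is Lipschitz, since $W_X$ is bounded and the equation bounds $W_Y$.

On the slip line, $\theta+\Pi(p,S_T)=r_+$ by construction, and $\theta-\Pi(p,S_T)=d+\int_0^Xv_{\rm in}$. By \eqref{triple}, the left side of the second identity equals $r_-$ at $X=0$. So it equals $r_-$ for all $\xi<x_1$. Hence $(p,\theta)$ agree on the slip line. \qed

\section{Determination of the height of the Mach stem}\label{secheight}
In this section, a subscript $\ka'$ on a norm refers to the weight $e^{-\ka'X}$. For a function $V$ on $\Sigma$, put
\[
v_\pm(V)=\frac{\im(e^{\pm i\ka_0}V)|_{Y=1}}{\cos\ka_0},
\]
so that $v_\pm(W_X)=v_\pm[W]$. Let $\mc Pg$ be the holomorphic solution of \eqref{strip} with $g_0=0$ and $v_-(\mc Pg)=g$.

\subsection{The growing solution}
Since $\tilde\la(X)\le\la'X$, the operator $\mc R$ is bounded from weight $e^{-\ka'X}$ to weight $e^{-\la'\ka'X}$. Let $\ka\le\ka'<\ka_0/\la'$. After a fixed number of applications of $\mc S\mc R$, we reach the weight $e^{-\ka X}$, where \eqref{loop} applies. Hence
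\begin{equation}\label{neumann}
(I-\mc S\mc R)^{-1}=\sum_{j\ge0}(\mc S\mc R)^j
\end{equation}
converges with weight $e^{-\ka'X}$, in $L^2(d\tau)$ and in $H^2(d\tau)$, uniformly in $\eps$.

Let $V_0=e^{\ka_0\omega}$, and define
\[
V_{\mc R}=V_0+\mc P\mc R(I-\mc S\mc R)^{-1}v_+(V_0),\qquad \Gamma(\mc R)=\int_0^1V_{\mc R}(iY)\,dY .
\]
The function $V_{\mc R}$ is holomorphic, is real on the stem and the wall, and satisfies $v_-=\mc Rv_+$.

As $h\to0$, $\mc R$ converges strongly in the weighted $L^2$ spaces to $\mc R_0v=R\la\,v(\la\,\cdot)$. So $\Gamma(\mc R)\to\Gamma(\mc R_0)$.

\begin{lem}\label{lemsign}
$\Gamma(\mc R_0)>0$.
\end{lem}
\begin{proof}
Replace $R$ by a parameter $R'$ between $0$ and $R$. By \eqref{neumann}, $\Gamma$ is continuous in $R'$. It is positive for $R'=0$, since $V_0>0$ on the stem. So it suffices to show that $\Gamma$ never vanishes.

Suppose that $\Gamma=0$, and let $F=P+i\Theta=\int_0^zV_{\mc R_0}\,dz$. Then $F$ is real on the wall and imaginary on the stem. It is Lipschitz on bounded sets, $F(0)=F(i)=0$, and $|F|\le Ce^{\ka_0X}$. On the slip line, the functions $\varsigma_\pm=\Theta\pm\Lambda_2P$ satisfy $\varsigma_-(X)=R'\varsigma_+(\la X)$.

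Apply Cauchy's theorem to $F^2/\sinh\pi z$ in $\Sigma$. This is allowed because $2\ka_0<\pi$. The integrals over the wall and the stem are real. On the slip line, $\sinh\pi z=-\sinh\pi X$ and $2\Lambda_2\im F^2=\varsigma_+^2-\varsigma_-^2$. Hence
\[
\int_0^\infty\frac{\varsigma_+^2\,dX}{\sinh\pi X}=\int_0^\infty\frac{\varsigma_-^2\,dX}{\sinh\pi X}
=R'^2\int_0^\infty\frac{\varsigma_+^2\,dX}{\la\sinh(\pi X/\la)}\le R'^2\int_0^\infty\frac{\varsigma_+^2\,dX}{\sinh\pi X}.
\]
Since $|R'|<1$, we get $\varsigma_\pm=0$, and so $F=0$. This is impossible, because $V_{\mc R_0}-V_0$ grows more slowly than $V_0$.
\end{proof}

\subsection{The angle as a function of the height}
\begin{lem}\label{lemlaw}
There is $C_*>0$ such that every fixed point $W$ of $\mc J_h$ satisfies \eqref{law} with $\vt=\vt[W]$, uniformly as $h\to0$. Moreover $\theta_T<0$ for small $h$.
\end{lem}
\begin{proof}
Put $\mathfrak m=\eps^ne^{-\ka_0L/\eps}$. Choose $\ka_1\in(\ka_0/2,\ka_0)$ with $(\ka_0-\ka_1)L<c_0$, and choose $\ka_2$ with $\ka_0<\ka_2<\min(2\ka_0,\ka_0/\la')$.

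1. We localize the problem. For a small $\eta'>0$, let $\chi(\xi)$ equal $1$ for $\xi\le L+\eta'$ and $0$ for $\xi\ge L+2\eta'$. Put
\[
F=(F_1,F_2)=\chi(U-U_3),\qquad v=v_+[F].
\]
Call a term remote if it is supported in $\xi\ge L+\eta'$ and its norms on unit blocks are at most $\eps^{-C}$. Up to remote terms,
\begin{equation}\label{Feq}
\begin{aligned}
&F_Y+\mc A_0F_X=-(\mc A(U,\sigma)-\mc A_0)F_X,\\
&F_1|_{X=0}=\fp_0(\sigma)-p_3,\qquad F_2|_{Y=0}=\chi\theta_w,\\
&(F_2-\Lambda_2F_1)|_{Y=1}-d=\int_0^X\mc Rv+\chi\int_0^X\big(N+\mc R(r'-v)\big)+\chi\big(\Pi(p,S_T)-\Lambda_2(p-p_3)\big).
\end{aligned}
\end{equation}
On the support of $\chi$, $\mc R(r'-v)$ involves only values in $X<L/\eps$. There $r'-v$ is quadratic in $F$.

2. We show that, for $\ka'\in\{\ka_0/2,\ \ka_2/2,\ \ka_1\}$ and small $\eta'$,
\begin{equation}\label{decay}
\|F\|_{\mc X_{\ka'}}\le C\eps^ne^{-\ka'L/\eps}.
\end{equation}
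By (W), the function $(0,\chi\theta_w)$ and its derivatives up to order $4$ obey this bound. So do all remote terms.

Subtract $(0,\chi\theta_w)$ from $F$, and move the term $(\mc A-\mc A_0)F_X$ into the operator. Then Lemma \ref{lemmodel} applies with $\delta=C\eta'$. Apart from $\int_0^X\mc Rv$, the remaining terms on the stem and the slip line have norm at most $(C\eta'+o(1))\|F\|_{\mc X_{\ka'}}$. For $N$, this follows from Lemma \ref{lemouter}(ii). Hence
\[
F=\mc L_0^{-1}\Big(0,0,\int_0^X\mc Rv\Big)+F',\qquad
\|F'\|_{\mc X_{\ka'}}\le C\eps^ne^{-\ka'L/\eps}+(C\eta'+o(1))\|F\|_{\mc X_{\ka'}} .
\]
Taking outgoing traces gives $v=\mc S\mc Rv+v_+[F']$. By \eqref{neumann}, $\tn v_{\ka'}\le C\|F'\|_{\mc X_{\ka'}}$. Therefore $\|F\|_{\mc X_{\ka'}}\le C\|F'\|_{\mc X_{\ka'}}$, and \eqref{decay} follows.

3. As in the proof of Lemma \ref{lemmodel}, \eqref{Feq} gives a problem \eqref{strip} for $V=\pt_X(F_1+iF_2)$. The datum $\mc Rv$ contributes $\mc P\mc Rv$. We divide the other data into two groups.

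The first group consists of the term containing $N$ and of the quadratic terms cut off to $X<2$. By \eqref{decay} and Lemma \ref{lemouter}(ii), its norm with weight $e^{-\ka_1X}$ is at most
\[
Ce^{-(c_0+\ka_1L)/\eps}+Ce^{-2\ka_1L/\eps}=o(\mathfrak m).
\]
We apply Lemma \ref{lemstrip}(i) to this group.

The second group is supported in $X>1$. It consists of the wall datum $\pt_X(\chi\theta_w)$, the rest of the quadratic terms, and the remote terms. We apply Lemma \ref{lemstrip}(ii). By \eqref{decay} with $\ka'=\ka_2/2$, the norm of this group with weight $e^{-\ka_2\tau}$ is $O(e^{-\ka_2L/\eps})=o(\mathfrak m)$.

It remains to compute $a$. By \eqref{decay} with $\ka'=\ka_0/2$ and the Cauchy--Schwarz inequality, the quadratic terms contribute $O(\eps^{2n}e^{-\ka_0L/\eps})$. The remote terms contribute $o(\mathfrak m)$. The wall starts to bend at
\[
X=\frac{L-x_s(0)}\eps=\frac L\eps+\frac{\cot\beta(\vt_N)}b+o(1).
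\]
By (W), we obtain
\[
a=\int e^{-\ka_0\tau}\pt_X(\chi\theta_w)\,d\tau+o(\mathfrak m)=-(a_0+o(1))\,\mathfrak m,\qquad
a_0=\frac{a_w\,n!}{\ka_0^n}\,e^{-\ka_0\cot\beta(\vt_N)/b}.
\]

4. We have shown that $V=\mc P\mc Rv+aV_0+V'$, where $V'=o(\mathfrak m)$ in $H^1(\mathbb S)$ with weight $e^{-\ka_2X}$. Take outgoing traces and use \eqref{neumann} in $L^2$ with $\ka'=\ka_2$. This gives $V=aV_{\mc R}+o(\mathfrak m)$ in $L^1(dY)$ on the stem.

On the stem, $\theta_Y=\re V$ up to a quadratic term, which is $o(\mathfrak m)$. Since $\theta=0$ at the foot,
\[
\theta_T=-\big(a_0\Gamma(\mc R_0)+o(1)\big)\,\mathfrak m .
\]
This is negative by Lemma \ref{lemsign}. Finally, $p_T=\fp_0(\theta_T)=p_3+O(\theta_T^2)$. So \eqref{triple} gives \eqref{law} with
\[
C_*=a_0\,\Gamma(\mc R_0)\,\frac{\pt_\theta\fp_1(0;\vt_N)}{\pt_\vt\fp_1(0;\vt_N)}>0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}
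Let $E(h)=C_*h^ne^{-\ka_0L/(bh)}$. By Lemma \ref{lemlaw}, there is $h_2\le h_0$ such that every fixed point with $h\le h_2$ satisfies $\theta_T<0$ and
\begin{equation}\label{twosided}
\tfrac12E(h)\le\vt[W]-\vt_N\le2E(h).
\end{equation}
Put $\delta_0=E(h_2)/2$. Given $\vt\in(\vt_N,\vt_N+\delta_0)$, choose $h_1<h_2$ with $2E(h_1)<\vt-\vt_N$.

The sets $\mc K_h$, $h_1\le h\le h_2$, lie in one compact convex set $\mc K\subset\mc H$. They depend continuously on $h$ in the Hausdorff metric. Indeed, the defining norms are weakly lower semicontinuous. Also, if $W\in\mc K_h$ and $0<t<1$, then $tW\in\mc K_{h'}$ for $h'$ near $h$. So the nearest point projection $\pi_h$ onto $\mc K_h$ is continuous in $(h,W)$.

Consider the map
\[
(h,W)\mapsto\big(h',\ \mc J_h\pi_hW\big)
\]
on $[h_1,h_2]\times\mc K$, where $h'$ is the point of $[h_1,h_2]$ nearest to $h+\vt-\vt[\pi_hW]$. By the Schauder theorem, it has a fixed point $(h,W)$. Then $W\in\mc K_h$ and $\mc J_hW=W$.

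If $h=h_1$, then $\vt[W]\ge\vt$. If $h=h_2$, then $\vt[W]\le\vt$. Both contradict \eqref{twosided}. Hence $h_1<h<h_2$ and $\vt[W]=\vt$.

By Proposition \ref{proppseudo}, we have a solution of Problem \ref{pb2}. The estimates follow from $W\in\mc K_h$ and Lemma \ref{lemouter}. By \eqref{twosided}, $h\to0$ as $\vt\downarrow\vt_N$, and Lemma \ref{lemlaw} gives \eqref{law}. \qed

\section{Appendix}\label{secapp}
We first prove the positivity of \eqref{Qj}. On $[L+\eta/2,x_3]$, write $(p,\theta)=U^0(\xi)$. Then $p'<0$, $\theta<0$ and $\theta'=\Lambda p'$, where $\Lambda=\Lambda(p,S_2)$. All other quantities are evaluated at $(p,S_3)$.

Choose $k_j$ to cancel the $P\Theta$ term. Then
\[
bQ_j=\Big(E_1-\tfrac12K_jk\cos\theta\Big)P^2+\Big(E_2+\tfrac12K_jq\cos\theta\Big)\Theta^2,
\]
where
\begin{align*}
E_1&=-\big(j+\tfrac12\big)\pt_pk\;p'\cos\theta+\big(j-\tfrac32\big)k\theta'\sin\theta,\\
E_2&=-\big(j+\tfrac12\big)\big(mp'\cos\theta+q\theta'\sin\theta\big).
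\end{align*}
A direct computation gives $\pt_pk=\big(3-3M^2+(\gamma+1)M^4\big)/(\rho^3q^5)$. Therefore
\[
qE_1+kE_2=\frac{|p'|\cos\theta}{\rho^3q^4}\Big[\big(j+\tfrac12\big)\big(4(1-M^2)+(\gamma+1)M^4\big)-2(1-M^2)\rho q^2\Lambda|\tan\theta|\Big].
\]
Since $\rho q^2\Lambda\le M^2/2$ and $|\tan\theta|<1$, this is positive for $M\le1$.

If $k>0$, any $K_j$ with $-E_2/q<\frac12K_j\cos\theta<E_1/k$ makes $Q_j$ positive definite. If $k=0$, then $E_1>0$, and every large $K_j$ works. Every large $K_j$ also works if $k<0$. The admissible values form an open interval at each point, so a partition of unity gives a smooth $K_j$.

Next we verify (N) for $\gamma=7/5$ and large $M_0$. Normalize $\rho_0=q_0=1$. The jump conditions are smooth in $p_0=1/(\gamma M_0^2)$ up to $p_0=0$. By the implicit function theorem, it suffices to treat $p_0=0$.

Let $\alpha=\sin^2\beta$. Then
\[
\rho_1=6,\quad p_1=\tfrac56\alpha,\quad q_1\cos\vt=1-\tfrac56\alpha,\quad q_1^2=1-\tfrac{35}{36}\alpha,\quad p_3=\tfrac56 .
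\]
Across the reflected shock,
\[
\bu_1\cdot\bu_2=q_1^2-\frac{p_2-p_1}{\rho_1},\quad
q_2^2=q_1^2-(p_2-p_1)\Big(\frac1{\rho_1}+\frac1{\rho_2}\Big),\quad
\frac{\rho_1}{\rho_2}=\frac{6p_1+p_2}{6p_2+p_1}.
\]
Put $p_2=\frac56\zeta$ and $\Delta=36-30\alpha$. State $2$ is horizontal when $q_2=1-5\zeta/\Delta$. Comparing with the formula for $q_2^2$, this becomes
\[
H(\alpha,\zeta):=\frac{10}\Delta-\frac{25\zeta}{\Delta^2}-\frac{35}{36}\,\frac{6\alpha+\zeta}{6\zeta+\alpha}=0 .
\]
We have $H(\frac18,1)>0.008$ and $H(\frac17,1)<-0.003$. For $\frac18\le\alpha\le\frac17$ and $\zeta=1$,
\[
H_\alpha<\frac{300}{\Delta^2}-\frac{35^2}{36(6+\alpha)^2}<0,\qquad
H_\zeta=\frac{35^2\alpha}{36(6+\alpha)^2}-\frac{25}{\Delta^2}>0 .
\]
So there is a root with $p_2=p_3$ and $dp_2/d\alpha>0$. At this root, $q_1$ and $q_2$ exceed $0.8$, while the critical speed is $1/\sqrt6$. Hence both states are supersonic, both shocks lie on weak branches, and $d\vt/d\alpha>0$. This proves (N).

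\end{document}
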